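\documentclass[a4paper,12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathcal U}
\newcommand{\MM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On the nonexistence of weak solutions of the compressible Navier--Stokes equations with a continuous pressure law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
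We consider the barotropic compressible Navier--Stokes equations on the three-dimensional torus. Finite energy weak solutions are known to exist for large classes of non-monotone, locally Lipschitz pressure laws. We prove that this theory does not extend to continuous laws. For every $\gamma>3/2$ we construct a smooth force and a pressure law for which a homogeneous fluid initially at rest has no finite energy weak solution on any time interval. The law is H\"older continuous of every order less than one, and it equals $\rho^\gamma$ outside an arbitrarily short interval. The proof reduces the system, along particle paths, to a bistable ordinary differential equation with a mass constraint.

\section{Introduction}

\subsection{Motivation}

This paper is concerned with the initial value problem
\[
(P)\quad\left\{
\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\[4pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+(\nu-\mu)\nabla\dv u+\rho f,\\[4pt]
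\rho(0,\cdot)=1,\qquad(\rho u)(0,\cdot)=0,
\end{array}\right.
\]
on $\T=(\R/\mathbb Z)^3$. Here $\rho$ is the density, $u$ is the velocity, $f$ is a given force, and $\mu,\nu>0$ are the shear and longitudinal viscosities. The standard pressure law is $p(\rho)=A\rho^\gamma$.

For this law, global weak solutions with arbitrary finite energy data were obtained by Lions \cite{L} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$; see \cite{HPZ} for a recent extension to $\gamma>4/3$. Lions' compactness argument uses the monotonicity of $p$, and this led to the problem of existence for general pressure laws. Feireisl \cite{F} treated $C^1$ laws which are monotone for large densities. Bresch and Jabin \cite{BJ} removed monotonicity altogether, for locally Lipschitz laws with growth conditions on $p$ and $p'$. Laws depending also on $t$ and $x$ are studied in \cite{BJW}.

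The notion of weak solution, the energy inequality and the a priori estimates require only that $p$ be continuous and have the right growth. It is therefore natural to ask whether these two properties suffice for existence. In other words, is there an analogue of Peano's theorem for viscous compressible flow?

We show that the answer is negative, even for constant initial data and for laws which fail to be Lipschitz only by a power of a logarithm.

It is known that oscillations of the density persist if they are present initially \cite{S,T}. This does not prevent the existence of a solution for given data. Chae \cite{C} excluded certain global solutions in $\R^N$, under integrability conditions at infinity, when $\gamma\le N/4+1/2$. We know of no earlier example in which the time-dependent problem has no finite energy weak solution even locally in time.

\subsection{Main results}

Let $p$ be continuous on $[0,\infty)$ and equal to $A\rho^\gamma$ for large $\rho$. Set
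\[
H(\rho)=\rho\int_1^\rho\frac{p(s)-p(1)}{s^2}\,ds,\qquad
D(u)=\int_{\T}\mu|\curl u|^2+\nu|\dv u|^2 .
\]
We use the usual notion of solution. The energy inequality is required only in its weaker, integrated form.

\begin{definition}
A pair $(\rho,u)$ is a finite energy weak solution of $(P)$ on $[0,T]$ if the following hold.
\begin{itemize}
\item[$\bf(W_1)$] We have $0\le\rho\in C([0,T];L^1)\cap L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1)$ and $\rho|u|^2\in L^\infty(0,T;L^1)$, and $(P)$ holds in the sense of distributions on $[0,T)\times\T$.
\item[$\bf(W_2)$] For every $\Phi\in C^1([0,\infty))$ which is constant for large arguments,
\[
\Phi(\rho)_t+\dv(\Phi(\rho)u)+(\rho\Phi'(\rho)-\Phi(\rho))\dv u=0 .
\]
\item[$\bf(W_3)$] For a.e.\ $t\in(0,T)$,
\[
\int_{\T}\Big(\frac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^tD(u)\le\int_0^t\!\int_{\T}\rho f\cdot u .
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
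Let $A,\mu,\nu>0$, $\gamma>3/2$, $\alpha>1$ and $0<\delta_0<1/4$. There exist a pressure law $p$ and a force $f$ with the following properties.
\begin{itemize}
\item[\rm(i)] The law $p$ is smooth on $(0,\infty)\setminus\{1\}$ and equals $A\rho^\gamma$ for $|\rho-1|\ge\delta_0$. Moreover,
\begin{equation}\label{modulus}
|p(\rho)-p(\rho')|\le C|\rho-\rho'|\,\big|\log|\rho-\rho'|\big|^\alpha
\quad\text{for }\rho,\rho'\in[3/4,5/4].
\end{equation}
The force $f\in C^\infty([0,\infty)\times\T)$ is bounded and vanishes to infinite order at $t=0$. It is the gradient of a function of $t$ and $x_1$.
\item[\rm(ii)] For no $T>0$ does Problem $(P)$ possess a finite energy weak solution on $[0,T]$.
\end{itemize}
\end{theorem}

\begin{remark}
A solution on $\mathbb T^1$ or $\mathbb T^2$ is also a solution on $\T$. Hence the theorem holds in dimensions one and two as well. The force is essential in our construction, and we do not know whether $f=0$ is possible.
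\end{remark}

\begin{remark}
The restriction $\alpha>1$ has a simple explanation, which is not needed below. Let $p=A\rho^\gamma+q$ with $q$ compactly supported in $(0,\infty)$. The compactness argument of \cite{F} leads to the inequality
\[
\mathcal D(t):=\int_{\T}\big(\overline{\rho\log\rho}-\rho\log\rho\big)(t)
\le\frac1\nu\int_0^t\!\int_{\T}\big(\overline{q(\rho)}\,\rho-\overline{q(\rho)\rho}\big),
\]
where bars denote weak limits. If \eqref{modulus} holds with $\alpha=1$, then
\[
|(q(s)-q(\rho))(s-\rho)|\le C\Lambda\big(s\log(s/\rho)-s+\rho\big),\qquad\Lambda(r)=r\log(\mathrm e+1/r).
\]
Jensen's inequality gives $\mathcal D(t)\le C\int_0^t\Lambda(\mathcal D)$, and Osgood's lemma gives $\mathcal D=0$. Thus the theorem covers precisely the exponents for which this argument fails.
\end{remark}

Let us describe the mechanism informally. We choose $p$ and $f$ so that a rescaled density fluctuation $\theta$ approximately satisfies, along particle paths,
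\begin{equation}\label{model}
\frac{d\theta}{d\sigma}=\psi(\theta)+h-\Gamma,\qquad\sigma=\log t .
\end{equation}
The function $\psi$ is bistable and vanishes on $[-1,1]$. The stress $\Gamma$ is nearly the same for neighboring particles, and it keeps the local average of $\theta$ close to zero. The term $h$ consists of weak pulses which accumulate at $t=0$ and have shorter and shorter wavelengths. Each pulse separates neighboring particles, and the separation survives as long as they stay where $\psi$ is nondecreasing. At a fixed positive time, $\theta$ would then oscillate on arbitrarily small scales, in contradiction with Lusin's theorem.

The main difficulty is that all weak solutions have to be excluded. Neither uniqueness nor a bound on the density is available, and \eqref{model} comes with no initial condition at $\sigma=-\infty$. We deal with this by a relative energy estimate and a Lyapunov functional, which show that the total dissipation in \eqref{model} is finite. A second difficulty is that $\Gamma$ may drift slowly and bring separated particles together again. We rule this out by showing that the local averages of a suitable function $\Psi(\theta)$ converge almost everywhere as $t\to0$.

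Several ingredients come from earlier work. We use the relative energy inequality of \cite{FJN}, and our potential $\pi$ is a variant of Pego's change of variables \cite{P}. Functions such as $\Psi$ are the entropies of Novick-Cohen and Pego \cite{NP}. The persistence of a separation in the unstable range of a bistable equation with mass conservation is used by Hilhorst, Matano, Nguyen and Weber \cite[Lemma 6.4]{HMNW}. Nonexistence caused by events accumulating at the initial time appears, for sticky particles, in \cite{BN}.

Section \ref{s2} contains the construction of $p$ and $f$. In Section \ref{s3} we derive a precise form of \eqref{model} and introduce the Lyapunov functional. In Section \ref{s4} we pass to particle paths and prove Theorem \ref{main}\,(ii).

\section{Proof of Theorem \ref{main}\,(i)}\label{s2}

After rescaling time we may assume that $\nu=1$. Fix an integer $\beta\ge1$ with $1+1/\beta\le\alpha$, and set
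\[
a(t)=\exp(-t^{-\beta}/\beta),\quad K(t)=t^{-\beta},\quad
\kappa(t)=\frac{a'}a=\frac Kt,\quad\lambda(t)=t^{\beta+1/2},\quad d\sigma=\frac{dt}t .
\]
All estimates are meant for small $t$. We write $O^*(a^r)$ for a quantity bounded by $Ct^{-C}a(t)^r$ for some $C$. Note that $\int_0^ts^la(s)^r\,ds\le Ct^la(t)^r/\kappa(t)$ for $l\in\R$ and $r>0$.

\subsection{The bistable nonlinearity}

Choose an odd function $\psi_0\in C_c^\infty(-7,7)$ and a nonnegative function $\Xi\in C_c^\infty(1,2)$ such that:
\begin{itemize}
\item[$\bf(N_1)$] $\psi_0$ vanishes on $[0,1]$, is nondecreasing on $[0,2]$ and is nonincreasing on $[2,6]$, with $\psi_0(2)=3$, $\psi_0(3)=0$ and $\psi_0(6)=-5$;
\item[$\bf(N_2)$] $\int_{-6}^{-3}\Xi(\psi_0(\theta))\,d\theta=1$ and $\int_1^2\Xi(\psi_0(\theta))\,d\theta\le1/20$.
\end{itemize}
The last inequality is achieved by letting $\psi_0$ rise steeply from the value $1$ to the value $2$. Let $w$ be smooth, odd and nondecreasing, with $w=0$ on $[0,6]$, $0<w(\theta)<\theta$ on $(6,8)$ and $w(\theta)=\theta$ on $[8,\infty)$. Set
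\[
\psi(t,\theta)=\psi_0(\theta)-K(t)w(\theta).
\]
A hat will denote truncation at the levels $\pm4$. For small $t$ we have $\psi\le-4$ on $[6,\infty)$. Hence $\hat\psi$ is a Lipschitz function of $\theta$ which does not depend on $t$. Define
\[
\Psi(\theta)=\int_0^\theta\Xi(\hat\psi(s))\,ds .
\]
For $|\theta|\le8$ we have
\begin{equation}\label{Psi}
\hat\psi(\theta)<1\ \Longrightarrow\ \Psi(\theta)\ge0,\qquad
\hat\psi(\theta)>2\ \Longrightarrow\ \Psi(\theta)\le\frac\theta{10}-\frac1{20}.
\end{equation}
Indeed, in the first case either $\theta\ge0$ or $\Psi(\theta)=0$. In the second case either $\theta<-3$ and $\Psi(\theta)=-1$, or $1<\theta<3$ and $\Psi(\theta)\le1/20$.

We associate with $\psi$ the time-dependent pressure
\[
Q(t,z)=-\frac at\big(K\theta+\psi(t,\theta)\big),\qquad\theta=\frac z{a(t)} .
\]
It is odd in $z$, vanishes for $|z|\ge8a$, and satisfies
\begin{equation}\label{Q}
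|Q|\le C\kappa a,\qquad|Q_z|\le C\kappa,\qquad|Q_t|\le C\kappa^2a,\qquad\int_{-\infty}^zQ(t,s)\,ds\ge0 .
\end{equation}
The last integral equals $\frac{a^2}t\int_{|\theta|}^\infty\big(K(s-w(s))+\psi_0(s)\big)ds$, which is nonnegative when $K$ is large.

\subsection{The pressure law}

We place copies of $Q(t,\cdot)$, for a sequence of times $t$, on disjoint intervals of densities. Let $n=40\beta$. For $k\ge k_0$, with $k_0$ large, set
\[
\tau_k=k^{-1/n},\qquad a_k=a(\tau_k),\qquad c_k=k^3a_k,\qquad q_k(\rho)=\rho\,Q(\tau_k,\log\rho-c_k).
\]
The difference $\tau_k-\tau_{k+1}$ is comparable to $\tau_k^{n+1}$, so $a$ varies by a bounded factor on $[\tau_{k+1},\tau_k]$. The function $c(t)=t^{-3n}a(t)$ satisfies $tc'\ge c$, and therefore $c_k-c_{k+1}\ge k^2a_k/C$. Consequently the $q_k$ have disjoint supports, and
\begin{equation}\label{far}
|q_i(\rho)|\le C|\log\rho|,\qquad|q_i(\rho)|\le C\tau_i^n\,|\log\rho-c_k|\quad\text{for }i\ne k .
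\end{equation}
Let $p_0$ be nondecreasing, smooth on $(0,\infty)$, constant near $1$, and equal to $A\rho^\gamma$ for $|\rho-1|\ge\delta_0$. We define
\[
p=p_0+q,\qquad q=\sum_{k\ge k_0}q_k .
\]
By \eqref{Q}, the oscillation of $q_k$ on an interval of length $r$ is at most $C\kappa(\tau_k)\min(r,a_k)$. Since $\kappa=(\beta|\log a|)^{1+1/\beta}$, this is at most $Cr|\log r|^\alpha$ for $r\le1/2$. The supports being disjoint, \eqref{modulus} follows.

\subsection{The force}

One part of the force carries the density from the support of $q_{k+1}$ to that of $q_k$. Fix $0\le\eta\in C_c^\infty(0,1)$ with integral one, and let $\zeta_k(x)=c_k(1-k\eta(kx_1))$ for $0\le x_1<1$. For $\tau_{k+1}\le t\le\tau_k$ set
\[
\zeta(t,x)=\zeta_{k+1}(x)+(\zeta_k-\zeta_{k+1})(x)\int_0^{k(t-\tau_{k+1})/(\tau_k-\tau_{k+1})}\eta(s)\,ds,
\]
and let $\zeta=\zeta_{k_0}$ for $t\ge\tau_{k_0}$. Then $\zeta$ has zero spatial mean. On $[\tau_{k+1},\tau_k]\times\T$,
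\begin{equation}\label{zeta}
\zeta\le c_k,\quad\text{with equality outside a set of relative measure at most }2\tau_k^n .
\end{equation}

The other part consists of the pulses. Define $t_j$ by $\lambda(t_j)=2^{-j}$. For $N=4,16,64,\dots$ set
\[
g_N(t)=\frac1{|\log t_N|}\,\eta\Big(\frac{\log t}{\log t_N}-1\Big),\qquad s_N(x)=\cos(2\pi4^Nx_1),
\]
and let $h=\sum_Ng_Ns_N$. The function $g_N$ is supported in $(t_{2N},t_N)$, and
\begin{equation}\label{h}
\int g_N\,d\sigma=1,\qquad|h|\le\frac C{|\log t|}.
\end{equation}
On the support of $g_N$ we have $4^N\le\lambda(t)^{-2}$. Hence each derivative of $h$ is bounded by a power of $1/t$. Finally set
\[
F=\frac at\,h,\qquad U=-\nabla\Delta^{-1}\zeta_t,\qquad f=U_t+\nabla(\zeta_t+F).
\]
All derivatives of $\zeta$, $F$, $U$ and $f$ are $O^*(a)$. This proves Theorem \ref{main}\,(i).\qed

\section{Reduction to a bistable equation}\label{s3}

From now on we suppose that $(\rho,u)$ is a finite energy weak solution of $(P)$ on some interval $[0,T]$. We denote by $\|\cdot\|$ the norm of $L^2(\T)$ and by $\|\cdot\|_t$ that of $L^2((0,t)\times\T)$. We abbreviate $L^2(0,t;X)$ as $L^2_tX$. Integrals with no indicated domain or measure are over $\T$.

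\subsection{Rough bounds}

Let $b$ be smooth and nondecreasing, equal to $\log\rho$ on $[1/2,2]$, and constant on $[0,1/4]$ and on $[4,\infty)$. Let $H_0\ge0$ be defined as $H$, with $p_0$ in place of $p$.

If $\tilde q$ is the sum of any family of the $q_k$, then $H_{\tilde q}(\rho)=\rho\int_1^\rho\tilde q(s)s^{-2}ds$ is $C^1$, linear for large $\rho$, and nonnegative by \eqref{Q}. By $\bf(W_2)$ and the conservation of mass,
\begin{equation}\label{Hq}
\int H_{\tilde q}(\rho(t))=-\int_0^t\!\int\tilde q(\rho)\dv u .
\end{equation}

\begin{lemma}\label{rough}
The norms $\|u\|_{L^2_tH^1}$, $\|b(\rho(t))\|$, $\|\rho(t)-1\|_{L^{3/2}}$ and $\|\rho u(t)\|_{L^{2\gamma/(\gamma+1)}}$ are $O^*(a)$. Moreover, $\|p_0(\rho(t))-p_0(1)\|_{L^1}=O^*(a^2)$.
\end{lemma}

\begin{proof}
We have $|q|\le C|b|$ by \eqref{far}, and $\frac d{dt}\int b(\rho)^2\le C\|b(\rho)\|\,\|\dv u\|$ by $\bf(W_2)$. Set $\mathcal E=\int\frac12\rho|u|^2+H_0(\rho)+b(\rho)^2$. Then $\bf(W_3)$ and \eqref{Hq} give
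\[
\mathcal E(t)+\frac12\int_0^tD(u)\le C\int_0^t\big(\mathcal E+\|f\|_{L^\infty}^2\big).
\]
By Gronwall's lemma, the left-hand side is $O^*(a^2)$. To conclude, we use H\"older's inequality, the Poincar\'e inequality $\|u\|_{H^1}\le C(\|\nabla u\|+\|\sqrt\rho\,u\|)$, and the pointwise bounds
\[
|\rho-1|\,1_{\{\rho\le2\}}\le C|b(\rho)|,\qquad
|p_0(\rho)-p_0(1)|+\rho^\gamma1_{\{\rho>2\}}\le C\big(H_0(\rho)+b(\rho)^2\big).\qedhere
\]
\end{proof}

Write $D_tg=g_t+\dv(gu)-g\dv u$ for the material derivative. The density fluctuation
\[
z=b(\rho)-\zeta
\]
is bounded and satisfies
\begin{equation}\label{Dz}
D_tz=-\rho b'(\rho)\dv u-\zeta_t-u\cdot\nabla\zeta .
\end{equation}
Since $u\in L^2_tH^1$, the commutator lemma of DiPerna and Lions \cite{DL} shows that $D_t$ obeys the chain rule on smooth functions of $t$ and $z$. We write $Q$ for $Q(t,z(t,x))$ and define $\pi$ by
\begin{equation}\label{pi}
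\pi_t-\Delta\pi=F-Q,\qquad\pi(0)=0 .
\end{equation}

\begin{lemma}\label{lempi}
We have
\begin{equation}\label{pisharp}
\|\nabla\pi(t)\|^2+\|\pi_t\|_t^2+\|\Delta\pi\|_t^2\le C\kappa a^2 .
\end{equation}
The norms of $\pi_t$ in $L^2_tW^{1,6}$, of $\Delta\pi$ in $L^2_tL^\infty$, and of $\nabla^2\pi$ in $L^r((0,t)\times\T)$ for each $r<\infty$, are $O^*(a)$.
\end{lemma}

\begin{proof}
Since $|F-Q|\le C\kappa a$, the energy estimate for \eqref{pi} gives \eqref{pisharp}, and maximal regularity gives the bound on $\nabla^2\pi$. Next,
\[
\partial_t[Q(t,z)]=-\dv(Qu)+Q\dv u+Q_t+Q_zD_tz .
\]
By Lemma \ref{rough} and the embeddings $H^1\subset L^6$ and $L^2\subset W^{-1,6}$, this is $O^*(a)$ in $L^2_tW^{-1,6}$. Maximal regularity for the time derivative of \eqref{pi} yields the bound on $\pi_t$. The bound on $\Delta\pi$ then follows from \eqref{pi} and $W^{1,6}\subset C^{1/2}$.
\end{proof}

\subsection{The equation for the density fluctuation}

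\begin{proposition}\label{red}
Let $e=D_tz+\Delta\pi$. Then
\[
\|z(t)\|\le Ca,\qquad\|e\|_t+\|z\dv u\|_t\le Ct^{10\beta}a .
\]
\end{proposition}

\begin{proof}
Fix a small $t$ for which $\bf(W_3)$ holds, and let $Z(t)=\sup_{s\le t}\|z(s)\|$. Split $q=q^\flat+q^\sharp$, where $q^\flat$ is the sum of the $q_i$ with $\tau_i\le2t$.

We first show that
\begin{equation}\label{mis}
\|q^\flat(\rho)-Q\|_t\le Ct^{10\beta}(a+Z).
\end{equation}
Let $s\le t$ belong to $[\tau_{k+1},\tau_k]$, and suppose that $\zeta(s,x)=c_k$. If $|\log\rho-c_k|\le8a_k$, then $q^\flat(\rho)=\rho Q(\tau_k,z)$. This differs from $Q(s,z)$ by at most $C\kappa^2a\,s^{n+1}+O^*(a^2)$. Otherwise $Q(s,z)=0$, and $|q^\flat(\rho)|\le Ct^n|z|$ by \eqref{far}.

Suppose next that $\zeta(s,x)<c_k$. Then $Q$ and the $q_i$ with $i\ge k$ are bounded by $C\kappa(s)a(s)$. On the support of $q_i$ with $i<k$ we have $z\ge\log\rho-c_k>0$, so again $|q^\flat(\rho)|\le Ct^n|z|$. In view of \eqref{zeta},
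\[
\|q^\flat(\rho)-Q\|_t\le C\big(\kappa^2t^{n+1}+\kappa t^{n/2}\big)a+Ct^nZ+O^*(a^2),
\]
which implies \eqref{mis}.

Now set $\UU=U+\nabla\pi$ and $v=u-\UU$. Test the momentum equation with $\UU$ and the continuity equation with $|\UU|^2/2$. Lemmas \ref{rough} and \ref{lempi} justify this by mollification. Combining the results with $\bf(W_3)$, we obtain the relative energy inequality
\begin{multline*}
\int\Big(\frac12\rho|v|^2+H(\rho)\Big)(t)+\int_0^tD(v)\\
\le\int_0^t\!\int\rho(f-\UU_t-u\cdot\nabla\UU)\cdot v-\dv\UU\,\dv v-(p(\rho)-p(1))\dv\UU .
\end{multline*}
Here we used that $\UU$ is a gradient. By construction, $f-\UU_t+\nabla\dv\UU=\nabla Q$. We write $H=H_0+H_{q^\flat}+H_{q^\sharp}$, apply \eqref{Hq} to $q^\flat$, and drop the other nonnegative terms on the left. This gives
\begin{align*}
\|\dv v\|_t^2\le{}&\int_0^t\!\int(q^\flat(\rho)-Q)\dv v
+\int_0^t\!\int\big[(\rho-1)(f-\UU_t)-\rho u\cdot\nabla\UU\big]\cdot v\\
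&-\int_0^t\!\int\big(p_0(\rho)-p_0(1)+q^\sharp(\rho)\big)\dv\UU .
\end{align*}
The second integral is $O^*(a^3)$ by the two lemmas. Indeed, $v$ and $f-\UU_t$ are $O^*(a)$ in $L^2_tL^6$, and $2\gamma/(\gamma+1)>6/5$.

On the support of $q^\sharp$ we have $b(\rho)\ge a(2t)\ge a(t)^{1/2}$. Hence $|q^\sharp(\rho)|\le Ca(t)^{-1/2}b(\rho)^2$. Since $\dv\UU$ is $O^*(a)$ in $L^2_tL^\infty$, the third integral is $O^*(a^{5/2})$. Together with \eqref{mis}, these bounds yield
\[
\|\dv v\|_t\le Ct^{10\beta}(a+Z).
\]

Since $\dv u=\Delta\pi-\zeta_t+\dv v$, it follows from \eqref{Dz} that
\[
e=(1-\rho b'(\rho))(\Delta\pi-\zeta_t)-\rho b'(\rho)\dv v-u\cdot\nabla\zeta .
\]
Moreover $|1-\rho b'(\rho)|\le C|b(\rho)|$. Therefore
\begin{equation}\label{eZ}
\|e\|_t+\|z\dv u\|_t\le C\|\dv v\|_t+O^*(a^2)\le Ct^{10\beta}(a+Z).
\end{equation}
Finally, the chain rule for $z^2$ gives
\[
Z(t)\le\int_0^t\big(\|\Delta\pi\|+\|e\|+\|z\dv u\|\big).
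\]
Splitting $(0,t)$ into intervals on which $a$ doubles, we deduce from \eqref{pisharp} that $\int_0^t\|\Delta\pi\|\le Ca$. Thus $Z\le Ca+Ct^{10\beta}(a+Z)$, so that $Z\le Ca$. This and \eqref{eZ} prove the proposition for a.e.\ small $t$, and hence for all small $t$ by continuity.
\end{proof}

\subsection{A Lyapunov functional}

We introduce the rescaled quantities
\[
\theta=\frac za,\qquad\Gamma=\frac{t\pi_t}a,\qquad y=\frac1a\int_0^t\pi\,ds,\qquad\Theta=\psi(t,\theta)+h-\Gamma .
\]
Equation \eqref{pi} says that $\Theta=-K\theta-t\Delta\pi/a$. Hence
\begin{equation}\label{theta}
tD_t\theta=\Theta+te/a,
\end{equation}
which is the precise form of \eqref{model}. We also have
\begin{equation}\label{Gamma}
\Gamma=ty_{tt}+2Ky_t+my,\qquad m=\frac{ta''}a=t^{-1-2\beta}-(1+\beta)t^{-1-\beta}.
\end{equation}
The coefficient $m$ is comparable to $\lambda^{-2}$ and satisfies $-tm'\ge(1+2\beta)m$.

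Integrating $z_t+\Delta\pi=e+z\dv u-\dv(zu)$ in time, we obtain
\begin{equation}\label{xi}
\theta=-\Delta y+\xi_0+\dv\xi_1,\qquad\|\xi_0\|\le Ct^{10\beta},\qquad\|\xi_1\|=O^*(a^{2/3}).
\end{equation}
For the last bound we used $\|zu\|\le\|z\|_{L^3}\|u\|_{L^6}$ and the boundedness of $z$. It follows that
\begin{equation}\label{Theta}
\Theta=-t\Delta y_t-K(\xi_0+\dv\xi_1).
\end{equation}

Let $W(\theta)=\int_0^\theta w$, and let $V_0\ge0$ be a primitive of $-\psi_0$. Note that $V_0$ is bounded. Set
\[
E(t)=\frac t2\|\nabla y_t\|^2+\frac m2\|\nabla y\|^2,\qquad J(t)=E(t)+\int\big(V_0(\theta)+KW(\theta)\big).
\]

\begin{proposition}[Lyapunov functional]\label{lyap}
For some $T_0>0$, the function $J$ is bounded on $(0,T_0]$, and
\[
\int_0^{T_0}\big(\|\Theta\|^2+\|te/a\|^2+\|te/a\|+E\big)\,d\sigma<\infty .
\]
In particular, $\int W(\theta)\le Ct^\beta$.
\end{proposition}

\begin{proof}
The letter $r$ will denote nonnegative functions of $t$ which are $d\sigma$-integrable near $0$. If $\|g\|_t^2\le Ct^la^2$, an integration by parts shows that $t^{l'}\|g\|^2/a^2$ is $dt$-integrable near $0$ whenever $l+l'>\beta$. By Lemma \ref{lempi}, Proposition \ref{red} and \eqref{h}, each of the functions
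\begin{equation}\label{rem}
\frac{Kt}a\big(\|e\|+\|z\dv u\|\big),\quad\|te/a\|^2,\quad Kt^{10\beta}\|\Gamma\|,\quad a^{1/4}\|\Gamma\|_{W^{1,6}},\quad\|h\|^2
\end{equation}
is therefore of type $r$.

Let $V=V_0+KW$, so that $V_\theta=-\psi$. We have $\|\theta\|\le C$, $\|\psi(t,\theta)\|\le CK$ and $|V(t,\theta)-V(t,0)|\le CK\theta^2$. The chain rule and \eqref{theta} give
\[
t\frac d{dt}\int V+\beta K\int W\le-\int\psi\,\Theta+r\le-\frac12\|\Theta\|^2-\int\Gamma\Theta+r .
\]
By \eqref{xi} and \eqref{Theta}, $\int\Gamma\Theta\ge t\int\nabla\Gamma\cdot\nabla y_t-r$. By \eqref{Gamma},
\[
t\int\nabla\Gamma\cdot\nabla y_t=tE'+\Big(2K-\frac12\Big)t\|\nabla y_t\|^2-\frac{tm'}2\|\nabla y\|^2\ge tE'+(1+2\beta)E .
\]
Consequently
\begin{equation}\label{J}
tJ'+\frac12\|\Theta\|^2+(1+2\beta)E+\beta K\int W\le r .
\end{equation}
It only remains to show that $J$ is bounded.

From \eqref{pisharp} we obtain $\|\nabla y\|^2\le C/\kappa$ and $\|\nabla y_t\|^2\le C\kappa$. Hence $J\le CK$. By \eqref{J},
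\[
t(J/K)'+(1+\beta)E/K\le(C+r)/K .
\]
Thus $E/K$ is $d\sigma$-integrable, $J/K$ has a limit $\ell\ge0$ at $t=0$, and $J\le\ell K+C$.

To see that $\ell=0$, multiply \eqref{theta} by $\theta$ and integrate. We have $\theta w(\theta)\ge W(\theta)$. By \eqref{xi} and \eqref{Gamma},
\[
\int\theta\,\Gamma\ge\int\nabla y\cdot\nabla\Gamma-r\ge t\frac d{dt}\int\nabla y\cdot\nabla y_t-CE-r .
\]
It follows that
\[
t\frac d{dt}\Big(\frac12\|\theta\|^2+\int\nabla y\cdot\nabla y_t\Big)+K\int W\le C+CE+r .
\]
The expression in parentheses is bounded. Hence $\int_{t/2}^tJ\,d\sigma\le C+C\int_{t/2}^tE\,d\sigma$. Dividing by $K(t)$ and letting $t\to0$, we find $\ell=0$.
\end{proof}

\section{Proof of Theorem \ref{main}\,(ii)}\label{s4}

In Subsection \ref{s41} we write \eqref{theta} along particle paths. In Subsection \ref{s42} we study averages over balls of radius $\lambda(t)$. Subsection \ref{s43} shows that, near a typical point, particles stay where $\psi$ is nondecreasing. The contradiction is reached in Subsection \ref{s44}.

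Throughout, $j$ is a large integer and $I_j=[t_{j+1},t_j]$. These intervals all have the same $d\sigma$-length. Note that time increases as $j$ decreases.

\subsection{Particle paths}\label{s41}

We recall the superposition principle \cite[Theorem 8.2.1]{AGS}. Suppose that a weakly continuous family of probability measures solves a continuity equation, with a Borel velocity field which is square integrable with respect to these measures and to time. Then these measures are the time marginals of a probability measure concentrated on absolutely continuous integral curves of the field.

By $\bf(W_2)$, this applies to the images of $\rho(t)\,dx$ under $x\mapsto(x,b(\rho(t,x)))$, with the field $(u,-\rho b'(\rho)\dv u)$. We obtain a probability measure $\PP$ on paths $(X,R):[0,T_0]\to\T\times\R$ such that $X(t)$ has law $\rho(t)\,dx$. Almost surely, for a.e.\ $t$,
\begin{equation}\label{path}
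R=b(\rho(t,X)),\qquad\dot X=u(t,X),\qquad\dot R=-\big(\rho b'(\rho)\dv u\big)(t,X).
\end{equation}
Moreover $R(0)=0$, and the starting point $x=X(0)$ is uniformly distributed. By Lemma \ref{rough},
\begin{equation}\label{disp}
\E|X(t)-x|=O^*(a).
\end{equation}
Let $\vt(t)$ be the truncation at $\pm8$ of $(R(t)-\zeta(t,X(t)))/a(t)$, and let $\vt_j=\vt(t_j)$. Let $\Gamma_j(x)$ be the $d\sigma$-average of $\Gamma(t,x)$ over $I_j$.

\begin{lemma}\label{lempath}
We have $\sum_j4^{-j}\|\nabla\Gamma_j\|^2<\infty$. Furthermore, there are random variables $\delta_j\ge0$ with $\sum_j\E\delta_j^2<\infty$ such that, almost surely:
\begin{itemize}
\item[\rm(i)] $\osc_{I_j}\vt\le\delta_j$;
\item[\rm(ii)] if $\delta_j<1$, then $|\vt|<8$ on $I_j$ and
\[
\Big|\vt_j-\vt_{j+1}-\int_{I_j}\big(\psi(t,\vt)+h(t,x)-\Gamma_j(x)\big)\,d\sigma\Big|\le\delta_j^2;
\]
\item[\rm(iii)] $|\hat\psi(\vt_j)-\hat\Gamma_j(x)|\le C\delta_j$.
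\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Gamma},
\[
\int_{I_j}\Gamma\,d\sigma=y_t(t_j)-y_t(t_{j+1})+\int_{I_j}(2Ky_t+my)\,d\sigma .
\]
Since $E$ is bounded, it follows that $4^{-j}\|\nabla\Gamma_j\|^2\le Ct_j^{2\beta}+C\int_{I_j}E\,d\sigma$. This is summable.

At a.e.\ time at which $|\vt|<8$, we have $\rho(t,X)\le2$ and $t\dot\vt=(\Theta+te/a)(t,X)$. At a.e.\ other time, $\dot\vt=0$. Proposition \ref{lyap} therefore gives
\[
\sum_j\E\big(\osc_{I_j}\vt\big)^2\le C\,\E\int_0^{T_0}|t\dot\vt|^2\,d\sigma<\infty .
\]
It also gives
\[
\PP(|\vt(t)|\ge7)\le C\int W(\theta)+\|\rho-1\|_{L^1}\le Ct^\beta .
\]
Let $\mathcal B_j$ be the event that $|\vt|$ reaches $8$ on $I_j$. On this event, either $\osc_{I_j}\vt\ge1$ or $|\vt|\ge7$ throughout $I_j$. Hence $\sum_j\PP(\mathcal B_j)<\infty$.

Let $r_j$ be the left-hand side of the inequality in (ii) outside $\mathcal B_j$, and let $r_j=0$ on $\mathcal B_j$. Then
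\[
\E r_j\le C\int_{I_j}\Big(\|h-\Gamma\|_{C^{1/2}}\,\E|X(t)-x|^{1/2}+\|te/a\|\Big)\,d\sigma,
\]
which is summable by \eqref{rem} and \eqref{disp}. We set
\[
\delta_j=\osc_{I_j}\vt+1_{\mathcal B_j}+r_j^{1/2}+1/j .
\]
Then (i) and (ii) hold.

For (iii) we may assume that $\delta_j<1$. On $I_j$, the function $\psi(t,\vt(t))$ takes its values in the set $\{s:|\hat s-\hat\psi(\vt_j)|\le C\delta_j\}$. This set is an interval, so it contains the average of $\psi(t,\vt(t))$ over $I_j$. By (i), (ii) and \eqref{h}, that average differs from $\Gamma_j(x)$ by at most $C\delta_j$.
\end{proof}

\subsection{Convergence of local averages}\label{s42}

By a \emph{test sequence at $x_0$} we mean a sequence of smooth functions $\varphi_j\ge0$ with integral one, supported in $B(x_0,2^{-j})$, such that $\sup_j2^{-4j}\|\nabla\varphi_j\|_{L^\infty}<\infty$. We call a sequence of functions \emph{null} if it can be written as
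\[
Y_j^0+2^{-j}\dv Y_j^1,\qquad\text{where}\quad Y_j^*:=\sup_{i\ge j}\big(|Y_i^0|+|Y_i^1|\big)\to0\ \text{ in }L^1(\T).
\]
For a.e.\ $x_0$, the integrals of a null sequence against any test sequence at $x_0$ tend to zero. Indeed, by Lebesgue's differentiation theorem, the upper limit of their absolute values is at most $CY_i^*(x_0)$ for every large $i$.

Using conditional expectation with respect to the starting point, we define
\[
\bar\theta_j(x)=\E[\vt_j\,|\,x],\qquad\bar\Psi_j(x)=\E[\Psi(\vt_j)\,|\,x].
\]

\begin{lemma}\label{null}
The sequence $\bar\theta_j$ is null. There exists $\Psi_\infty\in L^\infty(\T)$ such that the sequence $\bar\Psi_j-\Psi_\infty$ is null.
\end{lemma}

\begin{proof}
Write $\|g\|_{(j)}=\|(1-4^{-j}\Delta)^{-1/2}g\|$. For $t\in I_j$, let $\bar\theta(t)=\E[\vt(t)\,|\,x]$, and let $\tilde\theta(t)$ be the truncation of $\theta(t)$ at $\pm8$. For every smooth $\varphi$,
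\[
\Big|\int(\bar\theta-\tilde\theta)\varphi\Big|\le8\|\nabla\varphi\|_{L^\infty}\E|X(t)-x|+8\|\varphi\|_{L^\infty}\|\rho-1\|_{L^1}.
\]
Thus the Fourier coefficients of the bounded function $\bar\theta-\tilde\theta$ are $O^*(a)$ at frequencies up to $j2^j$. Hence $\|\bar\theta-\tilde\theta\|_{(j)}\le C/j$. We also have
\[
\|\bar\theta_j-\bar\theta\|^2\le\E\delta_j^2,\qquad
\|\tilde\theta-\theta\|^2\le C\int W(\theta)\le Ct^\beta,\qquad
\|\theta\|_{(j)}^2\le CE+Ct^\beta,
\]
the last by \eqref{xi}. Averaging over $I_j$ and summing, we obtain $\sum_j\|\bar\theta_j\|_{(j)}^2<\infty$. In other words,
\[
\bar\theta_j=Y_j^0+2^{-j}\dv Y_j^1,\qquad\sum_j\big(\|Y_j^0\|^2+\|Y_j^1\|^2\big)<\infty .
\]
In particular, $\bar\theta_j$ is null. For $\chi\in H^1$ we have
\begin{equation}\label{prod}
\chi\bar\theta_j=\big(\chi Y_j^0-2^{-j}\nabla\chi\cdot Y_j^1\big)+2^{-j}\dv(\chi Y_j^1).
\end{equation}

Let $\Xi_j=\Xi(\Gamma_j)=\Xi(\hat\Gamma_j)$. Lemma \ref{lempath} gives $|\Psi'(\vt_j)-\Xi_j(x)|\le C\delta_j$ and
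\[
\sum_j\big(\|\Xi_j-\Xi_{j+1}\|^2+4^{-j}\|\nabla\Xi_j\|^2\big)<\infty .
\]
By \eqref{prod}, the sequence $\Xi_j\bar\theta_j$ is null. The uniformly bounded functions $G_j=\bar\Psi_j-\Xi_j\bar\theta_j$ satisfy
\[
G_j-G_{j+1}=\E\big[\Psi(\vt_j)-\Psi(\vt_{j+1})-\Xi_j(\vt_j-\vt_{j+1})\,\big|\,x\big]-(\Xi_j-\Xi_{j+1})\bar\theta_{j+1}.
\]
The first term on the right has $L^1$ norm at most $C\E\delta_j^2$. Applying \eqref{prod} and the Schwarz inequality to the second, we obtain
\[
G_j-G_{j+1}=Z_j^0+2^{-j}\dv Z_j^1,\qquad\sum_j\big(\|Z_j^0\|_{L^1}+\|Z_j^1\|_{L^1}\big)<\infty .
\]
Hence $G_j$ converges in distributions to a bounded function $\Psi_\infty$, and
\[
G_j-\Psi_\infty=\sum_{i\ge j}Z_i^0+2^{-j}\dv\sum_{i\ge j}2^{j-i}Z_i^1
\]
is null. Adding $\Xi_j\bar\theta_j$ completes the proof.
\end{proof}

\subsection{Particles near a typical point}\label{s43}

Fix a small $\e>0$. From now on, the constants $C$ do not depend on $\e$. Let $\MM$ be the Hardy--Littlewood maximal operator. It is bounded on $L^2$, and
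\begin{equation}\label{max}
|g(x)-g(x')|\le C|x-x'|\big(\MM|\nabla g|(x)+\MM|\nabla g|(x')\big)
\end{equation}
at Lebesgue points $x,x'$ of any $g\in H^1$. Almost surely, $X(t)$ is a Lebesgue point of $u(t)$ for a.e.\ $t$. Since $\rho\le2$ where $|\theta|<8$, we also have, almost surely,
\[
\int_0^{T_0}1_{\{|\vt|<8\}}\,\MM|\nabla u|(t,X)\,dt<\infty .
\]

By Lemma \ref{lempath} and the inner regularity of $\PP$, there are an index $j_0$ and a compact set $\Omega$ of paths, with $\PP(\Omega)>1-\e$, on which all the preceding almost sure statements hold and
\begin{equation}\label{good}
\sum_{j\ge j_0}\delta_j^2\le\e^2,\qquad\sup_{j\ge j_0}2^{-j}\MM|\nabla\Gamma_j|(x)\le\e .
\end{equation}
As in \cite{CDL}, it follows from \eqref{path}, \eqref{max} and Gronwall's lemma that two paths in $\Omega$ with the same starting point coincide on $[0,t_{j_0}]$. Let $S$ be the compact set of starting points of paths in $\Omega$. Then $\vt$ defines a function $\vt(t,x)$ on $(0,t_{j_0}]\times S$. This function is continuous, because $\Omega$ is compact.

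Let $\omega(x)=\PP(\Omega\,|\,x)$. Choose a Lebesgue point $x_0\in S$ of $\omega$ and $\Psi_\infty$, with $\omega(x_0)>1-\e$, outside the exceptional sets of the two null sequences in Lemma \ref{null}. Set
\[
S_j=S\cap B(x_0,2^{-j}).
\]
The functions $1-1_S$, $\bar\theta_j-1_S\vt_j$ and $\bar\Psi_j-1_S\Psi(\vt_j)$ are bounded in absolute value by $C(1-\omega)$. Hence, for every test sequence at $x_0$ and all large $j$,
\begin{equation}\label{mean}
\int_S\varphi_j\ge1-\e,\qquad\Big|\int_S\vt_j\varphi_j\Big|\le C\e,\qquad
\Big|\int_S\Psi(\vt_j)\varphi_j-\Psi_\infty(x_0)\Big|\le C\e .
\end{equation}

Let $x,x'\in S_j$ and $j_0\le i\le j$. By \eqref{max} and \eqref{good}, $|\Gamma_i(x)-\Gamma_i(x')|\le C\e\,2^{i-j}$. Lemma \ref{lempath}\,(iii) therefore gives
\begin{equation}\label{stress}
|\hat\psi(\vt_j(x))-\hat\psi(\vt_j(x'))|\le C\e .
\end{equation}
Write $[g]=g(x)-g(x')$ and $d_i=[\vt_i]$. Summing Lemma \ref{lempath}\,(ii) over the intervals between $t_j$ and $t_i$, we obtain
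\begin{equation}\label{pair}
\Big|d_i-d_j-\int_{t_j}^{t_i}\big([\psi(t,\vt)]+[h]\big)\,d\sigma\Big|\le C\e .
\end{equation}
It is important that the error in \eqref{pair} does not grow with $j-i$.

\begin{lemma}\label{unstable}
If $\e$ is small enough, there exists $j_1\ge j_0$ such that, for all large $j$,
\[
|\vt(t,x)|<2\qquad\text{for all }x\in S_j,\ t_j\le t\le t_{j_1}.
\]
\end{lemma}

\begin{proof}
We begin with an observation.
\begin{itemize}
\item[$(*)$] Let $c\in\R$ and $j_1\ge j_0$. If $|\vt_j-c|>\e$ on $S_j$ for every $j\ge j_1$, then $\vt-c$ has a constant sign on $[t_j,t_{j_1}]\times S_j$ for all large $j$.
\end{itemize}
Indeed, $S_j\subset S_i$ for $i\le j$, and $\osc_{I_i}\vt\le\e$. Hence $\vt(\cdot,x)-c$ does not vanish on $[t_j,t_{j_1}]$ when $x\in S_j$. For large $j$ its sign is that of $\vt(t_{j_1},x_0)-c$, by continuity.

Suppose that $|\vt_j|>1$ on $S_j$ for all large $j$. Then $(*)$ with $c=0$ contradicts \eqref{mean}. Thus, for infinitely many $j$, some point of $S_j$ satisfies $|\vt_j|\le1$. For these $j$, \eqref{stress} gives $\hat\psi(\vt_j)<1$ throughout $S_j$. By \eqref{Psi} and \eqref{mean},
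\[
\Psi_\infty(x_0)\ge-C\e .
\]

Next suppose that, for infinitely many $j$, some point of $S_j$ satisfies $|\vt_j-2|\le\e$. For these $j$ we have $\hat\psi(\vt_j)>2$ throughout $S_j$. By \eqref{Psi} and \eqref{mean},
\[
\Psi_\infty(x_0)\le-\frac1{20}+C\e,
\]
which is impossible for small $\e$. Hence $(*)$ applies with $c=2$. By \eqref{mean} the sign is negative, that is, $\vt<2$.

Finally, let $j$ be large and suppose that $|\vt_j+2|\le\e$ somewhere in $S_j$. Then $\hat\psi(\vt_j)<-2$ throughout $S_j$. Since $\vt_j<2$, this forces $\vt_j<-1$ on $S_j$, contrary to \eqref{mean}. Hence $(*)$ applies with $c=-2$ and gives $\vt>-2$. We take for $j_1$ the larger of the two indices obtained.
\end{proof}

\subsection{Proof of Theorem \ref{main}\,(ii)}\label{s44}

Let $N$ be a sufficiently large power of $4$. We claim that, for $N\le j\le2N$ and $x,x'\in S_j$,
\begin{equation}\label{order}
s_N(x)\ge s_N(x')\quad\Longrightarrow\quad\vt_j(x)\le\vt_j(x')+C_1\e,
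\end{equation}
where $C_1$ depends neither on $N$ nor on $\e$.

In \eqref{pair}, the $N$th pulse contributes a nonnegative amount. The only other pulses acting after $t_j$ have indices $N'\le N/4$. Their total contribution is at most
\[
C\sum_{N'\le N/4}4^{N'}2^{-N}\le\e
\]
in absolute value. By Lemma \ref{unstable}, both particles stay in $[-2,2]$ until time $t_{j_1}$, and $\psi$ is nondecreasing there. Thus, if $j_1<i\le j$ and $d_i\ge2\e$, then $[\vt]\ge0$ and $[\psi(t,\vt)]\ge0$ on $I_{i-1}$.

Suppose that $d_j>C_1\e$ with $C_1$ large. Then \eqref{pair} and downward induction give
\[
d_i\ge d_j-C\e\ge2\e\qquad\text{for }j_1\le i\le j .
\]
For $i=j_1$ and $N$ large, this contradicts the continuity of $\vt(t_{j_1},\cdot)$ at $x_0$. The claim is proved.

The period of $s_N$ is $2^{-2N}$. We can therefore find two test sequences at $x_0$ whose terms of index $2N$ are supported in $\{s_N>1-\e^2\}$ and in $\{s_N<-1+\e^2\}$, respectively, for every $N$. By \eqref{mean}, there exist $x^+,x^-\in S_{2N}$ such that
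\begin{equation}\label{start}
\pm s_N(x^\pm)>1-\e^2,\qquad\vt_{2N}(x^+)\ge-C\e,\qquad\vt_{2N}(x^-)\le C\e .
\end{equation}

Let $N\le j\le2N$. The set $\{|s_N|>1-\e^2\}$ occupies a fraction at most $C\e$ of $B(x_0,2^{-j})$. At every other point $x$ of $S_j$, \eqref{order} gives
\[
\vt_j(x^+)-C_1\e\le\vt_j(x)\le\vt_j(x^-)+C_1\e .
\]
We integrate against the test sequence obtained by rescaling a fixed bump function, and use \eqref{mean}. This yields
\begin{equation}\label{side}
\vt_j(x^+)\le C\e,\qquad\vt_j(x^-)\ge-C\e\qquad\text{for }N\le j\le2N .
\end{equation}

Now let $d_j=\vt_j(x^+)-\vt_j(x^-)$. If $d_j\ge-1/2$, then \eqref{side} places both $\vt_j(x^+)$ and $\vt_j(x^-)$ in $[-3/4,3/4]$. During $I_{j-1}$ both particles then remain in $[-1,1]$, where $\psi$ vanishes. By \eqref{start} we have $d_{2N}\ge-C\e$. Applying \eqref{pair} from the initial index $2N$, we obtain by downward induction
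\[
d_j\ge\int_{t_{2N}}^{t_j}g_N\,d\sigma-C\e\ge-\frac12\qquad\text{for }N\le j\le2N .
\]
In particular $d_N\ge1-C\e$, by \eqref{h}. On the other hand, \eqref{side} gives $d_N\le C\e$. For small $\e$ this is a contradiction. Hence Problem $(P)$ has no finite energy weak solution, and Theorem \ref{main} is proved.\qed

\end{document}
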